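\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{kollar}{Koll\'ar's theorem}
\newtheorem*{propone}{Proposition A.1}
\newtheorem*{proptwo}{Proposition A.2}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\newcommand{\kb}{{\overline k}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\ev}{\mathrm{ev}}

\title[Hilbert irreducibility for rationally connected varieties]{Hilbert's irreducibility theorem for rationally connected varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X$ be a smooth integral variety over a field $K$. By a \emph{cover} of $X$ we mean a finite \'etale morphism $Y\to U$, where $U\subset X$ is open and $Y$ is connected (connected schemes are nonempty). A subset of $X(K)$ is \emph{thin} if, outside a proper closed subset of $X$, it is contained in the union of the images of the sets $Y_i(K)$ for finitely many covers $Y_i$ of degree at least $2$ (see \cite[Chap.~3]{Se}). The variety $X$ has the \emph{Hilbert property} if $X(K)$ is not thin, and $K$ is \emph{Hilbertian} if $\PP^1_K$ has this property. The following question goes back to Colliot-Th\'el\`ene and Sansuc \cite{CTS}; see \cite{DSW} for this formulation.

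\smallskip
\emph{Does every unirational variety over a Hilbertian field $K$ have the Hilbert property?}
\smallskip

A positive answer for $K$ implies that every finite group is a Galois group over $K$. It also implies that every finite split embedding problem over $K$ is solvable, as conjectured by D\`ebes and Deschamps \cite{DD}. The same question arises for rationally connected varieties with a rational point (see Corvaja and Zannier \cite{CZ}).

Most known results concern special varieties: reductive groups \cite{CTS}, more general linear groups and their quotients by connected subgroups \cite{BFP}, and various surfaces, most recently some del Pezzo surfaces of degree one \cite{DSW}. The survey of Fehm and Javanpeykar \cite{FJ} gives a full account. As for special fields, the answer is positive over Hilbertian fields which are pseudo algebraically closed, since there every geometrically integral variety has the Hilbert property. Over function fields of curves over large fields, such as $\mathbf R(t)$ or $\mathbf Q_p(t)$, the Galois-theoretic consequences are theorems of Harbater \cite{Ha}, Pop \cite{Po1}, and Harbater and Stevenson \cite{HS}. To our knowledge the question itself has remained open for these fields.

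In this paper we answer it for all of them. Rational connectedness is enough, and if it is taken in the separable sense the characteristic is arbitrary.

Recall that a field $k$ is \emph{large} if the $k$-points of every smooth integral $k$-variety are Zariski dense as soon as there is one. Equivalently, every $k$-variety with a $k((s))$-point has a $k$-point \cite[Prop.~1.1]{Po1}. Algebraically closed fields, real closed fields, local fields and infinite algebraic extensions of finite fields are large. A smooth, projective, geometrically integral variety $X$ is \emph{separably rationally connected} if, over an algebraic closure, there is a morphism $f:\PP^1\to X$ with $f^*T_X$ ample. In characteristic zero this is the same as being rationally connected, and it holds for unirational varieties and Fano varieties \cite[IV.3, V.2]{Ko1}.

\begin{theorem}
Let $k$ be a large field, $C$ a smooth, projective, geometrically connected $k$-curve, and $K=k(C)$. Let $X$ be a smooth, projective, separably rationally connected $K$-variety with a $K$-point $x_0$. Then $X$ has the Hilbert property.

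More precisely, let $S$ be a finite set of closed points of $C$, and for $v\in S$ let $\Omega_v$ be a neighbourhood of $x_0$ in $X(K_v)$. There exist a smooth, geometrically integral $k$-variety $M$, with $M(k)$ Zariski dense, and a $K$-morphism $e:M_K\to X$ with the following properties.
\begin{itemize}
\item[(i)] For all $m\in M(k)$ and $v\in S$, the point $e(m)$ lies in $\Omega_v$.
\item[(ii)] For every cover $Y\to U\subset X$ there is a dense open set $M_Y\subset M$ such that, for all $m\in M_Y(k)$, the point $e(m)$ lies in $U$ and the fibre of $Y$ at $e(m)$ is the spectrum of a field. If $Y\times_k\kb$ is connected, this field is a regular extension of $k$.
\end{itemize}
\end{theorem}

The variety $M$ does not depend on the cover. Thus $X(K)$ contains a set of points \emph{of bounded height} which is not thin.

Over number fields, the Hilbert property is often deduced from weak approximation away from finitely many places \cite[Thm.~3.5.7]{Se}. When $k$ is algebraically closed of characteristic zero, Hassett and Tschinkel \cite{HT} proved this form of approximation, and the first assertion of Theorem~1 can be derived from their work. For other fields $k$ such approximation fails. For instance, let $X$ come from a real cubic surface whose real locus has two components. An $\mathbf R(t)$-point maps $\PP^1(\mathbf R)$ into a single component, so weak approximation fails at every pair of real places of $\mathbf R(t)$.

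Section 2 gives a form of Theorem 1 over an arbitrary ground field and some consequences. One of them answers the question over Hilbertian fields of characteristic zero which are themselves large. The appendix proves a converse: over $\mathbf C(t)$, $\mathbf R(t)$ or $\mathbf Q_p(t)$, a smooth projective variety is rationally connected and has a rational point if and only if its set of rational points is not a countable union of thin sets.

The proof views $K$-points as sections of a model of $X$ over $C$, and it establishes a Bertini theorem for one family of sections. It uses the following earlier ideas. Koll\'ar \cite{Ko2} showed how to smooth a comb with conjugate teeth over a large field. Colliot-Th\'el\`ene \cite{CT} applied this to Galois covers of the line, by checking the connectedness of a cover on the comb. Koll\'ar \cite{Ko3} then proved a Lefschetz theorem for rational curves, which is our main outside input. In those papers the ambient variety is defined over $k$ and the handle of the comb is contracted to a point. Here the handle is a section and the teeth lie in distinct fibres, as in Graber, Harris and Starr \cite{GHS} and in \cite{HT}. We smooth twice. The first smoothing makes the handle move freely. In the second, a single tooth accounts for the monodromy along the fibres. This tooth can be moved into general position along with the handle, which is why one family serves for all covers.

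\section{Proof of Theorem 1}

Let $\Kb$ be an algebraic closure of $K$ and $\kb$ the algebraic closure of $k$ in it. We may replace $X$ by $X\times\PP^3$, each $Y$ by $Y\times\PP^3$ and each $\Omega_v$ by $\Omega_v\times\PP^3(K_v)$. We therefore assume $\dim X\ge3$.

Call $F:W\times\PP^1\to X$ a \emph{good family} if $W$ is a smooth, geometrically irreducible $K$-variety and, for every geometric point $w$ of $W$, the map $F_w:\PP^1\to X$ is a closed immersion with $F_w^*T_X$ ample. We use the following statement \cite[Thms.~3 and 6, Rem.~4, Cor.~7]{Ko3}, which is valid over any field.

\begin{kollar}
Let $X$ be a smooth, projective, separably rationally connected $K$-variety of dimension at least $3$.
\begin{itemize}
\item[(a)] For every $x\in X(K)$ there is a good family with $W$ open in $\mathrm{Hom}(\PP^1,X,0\mapsto x)$.
\item[(b)] There is a good family, with $F$ smooth, which has the following property. For every irreducible $\Kb$-variety $Y$ with a dominant morphism $Y\to X_\Kb$, the pull-back $F_w^*Y$ is irreducible for all $w$ in a dense open subset of $W_\Kb$.
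\end{itemize}
\end{kollar}

\medskip
(1) We first choose a model. Start from a flat projective model of $X$ over $C$. The point $x_0$ extends to a section. After finitely many blow-ups with centres in closed fibres, this section lies in the locus which is smooth over $C$ (N\'eron's smoothening, \cite[3.1, Thm.~3]{BLR}). Keeping only that locus, we get a smooth quasi-projective morphism
$$\pi:\cX\to C$$
with generic fibre $X$, and a section $\sigma_0$ extending $x_0$.

Let $v\in S$. Blow up the point $\sigma_0(v)$ and remove the strict transform of the fibre over $v$. The new model is smooth over $C$, and $\sigma_0$ lifts to it. Its $\widehat{\mathcal O}_v$-points are those of the old model which reduce to $\sigma_0(v)$ \cite[3.2]{BLR}. After $r$ repetitions they are the points congruent to $\sigma_0$ to order $r$. We may thus assume that $\cX(\widehat{\mathcal O}_v)\subset\Omega_v$ for all $v\in S$. Every section of $\pi$ then satisfies (i).

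\medskip
(2) A tooth must be defined over the residue field of the point at which it is attached. The next lemma, a case of a theorem of Poonen \cite{Poo}, provides such teeth.

\begin{lemma}
Let $k$ be infinite and let $T\to C$ be a smooth morphism, with $T$ nonempty. There is a closed point $\tau\in T$, with image $c\in C$, such that $k(\tau)=k(c)$ and $k(c)/k$ is separable.
\end{lemma}

\begin{proof}
After shrinking, we have an \'etale map $u$ from an open set of $C$ to $\Aff^1$, and an \'etale map $T\to\Aff^1\times\Aff^r$ whose first coordinate is $u$. Replace $T$ by its fibre over a $k$-point of $\Aff^r$, chosen so that this fibre is nonempty. Now $u:T\to\Aff^1$ is \'etale. Shrinking again, we find a function $y$ such that $(u,y):T\to\Aff^2$ is an immersion. By Bertini's theorem, a general line $y=au+b$ with $a,b\in k$ meets $T$ in a nonempty \'etale $k$-scheme. For a point $\tau$ of that scheme, $k(\tau)$ is separable over $k$ and is generated by $u(\tau)\in k(c)$.
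\end{proof}

(3) Fix a divisor $A$ on $C$ of degree greater than the genus of $C$. Call a vector bundle $E$ on $C$ \emph{positive} if $H^1(C,E(-A))=0$. For each geometric point $c$, the divisor $A-c$ is linearly equivalent to an effective divisor. A positive bundle therefore satisfies $H^1(E(-c))=0$ for all $c$. In particular $H^1(E)=0$ and $E$ is globally generated. A vector bundle which contains a positive subsheaf of the same rank is positive. Call a section $\sigma$ of $\pi$ \emph{free} if its normal bundle $E_\sigma=\sigma^*T_{\cX/C}$ is positive.

A \emph{comb} with handle $\sigma$ is a curve
$$\Gamma=\sigma(C)\cup T_1\cup\dots\cup T_r\subset\cX\qquad(r\ge0)$$
of the following kind. The map $\sigma$ is a section of $\pi$. The tooth $T_i\simeq\PP^1_{k(c_i)}$ lies in the fibre over a closed point $c_i$ and passes through $\sigma(c_i)$. The $c_i$ are distinct and separable over $k$, and $T_{\cX/C}$ is ample on each $T_i$. Over $\kb$, the curve $\Gamma$ is nodal and $T_i$ splits into $[k(c_i):k]$ conjugate teeth. Let $E_\Gamma\supset E_\sigma$ be the sheaf of rational sections of $E_\sigma$ which are regular away from the $c_i$ and have at most a simple pole at $c_i$, in the direction tangent to $T_i$.

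\begin{lemma}
Let $\Gamma$ be a comb with $E_\Gamma$ positive. The $k$-point $[\Gamma]$ of the Hilbert scheme of $\cX/k$ has a smooth, geometrically integral open neighbourhood $H$, containing a dense open set $M$ whose geometric points are free sections. The evaluation map $\ev:M\times C\to\cX$ is smooth, and $M(k)$ is Zariski dense in $M$.
\end{lemma}

\begin{proof}
The deformation argument is that of \cite[\S2]{GHS}. We compute over $\kb$. The curve $\Gamma$ is a local complete intersection; let $\cN$ be its normal bundle. Near a node there are coordinates in which $\Gamma$ has equations $xy=z_1=\dots=z_n=0$. These show that $\cN|_{\sigma(C)}=E_\Gamma$, and that for each tooth $T$ the bundle $\cN|_T$ contains $N_{T/\cX}$ with finite colength.

The bundle $T_\cX|_T$ is an extension of $\mathcal O_T$ by an ample bundle. It is therefore globally generated, and so is its quotient $N_{T/\cX}$. Hence $H^1(T,\cN|_T(-p_T))=0$, where $p_T$ is the node on $T$. For any line bundle $L$ on $C$, the bundle $\pi^*L$ is trivial on the teeth, so there is an exact sequence
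$$0\to\bigoplus_T\cN|_T(-p_T)\to\cN\otimes\pi^*L\to E_\Gamma\otimes L\to0.$$
It gives $H^1(\Gamma,\cN)=0$ and $H^1(\Gamma,\cN\otimes\pi^*\mathcal O(-A))=0$. It also shows that $H^0(\Gamma,\cN)\to H^0(C,E_\Gamma)$ is onto.

By the first vanishing, the Hilbert scheme is smooth at $[\Gamma]$, with tangent space $H^0(\Gamma,\cN)$. Let $H$ be a smooth connected open neighbourhood of $[\Gamma]$ over $k$. Since $H$ has a $k$-point, it is geometrically integral. Since $k$ is large, $H(k)$ is dense.

As $E_\Gamma$ is globally generated, $H^0(\Gamma,\cN)$ maps onto the fibre of $\cN$ at each node. It thus maps onto the one-dimensional space of first order deformations of that node. So each node persists only along a hypersurface in the formal neighbourhood of $[\Gamma]$, and the general curve of the family $H$ is smooth. This curve is geometrically connected, because $h^0(\mathcal O_\Gamma)=1$, and it has degree one over $C$. It is therefore a section. By semicontinuity and the second vanishing, it is a free section. This defines $M$.

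The tangent space of $M$ at a free section $\sigma$ is $H^0(C,E_\sigma)$, and it generates $E_\sigma$. The differential of $\ev$ is thus everywhere onto, so $\ev$ is smooth.
\end{proof}

(4) We claim that there is a comb $\Gamma_1$ with handle $\sigma_0$ and $E_{\Gamma_1}$ positive. Among the combs with handle $\sigma_0$, choose $\Gamma_1$ so that $h^1(E_{\Gamma_1}(-A))$ is least. If this number is not zero, Serre duality gives a nonzero homomorphism
$$\xi:E_{\Gamma_1}\to\omega_C(A).$$
At the generic point of $C$, it is a nonzero linear form on $T_{x_0}X$.

Take the family (a) of Koll\'ar's theorem for $x=x_0$. Consider the map $W\to T_{x_0}X$ which sends $w$ to the derivative of $F_w$ at $0$. Its differential is the evaluation of sections of $F_w^*T_X(-1)$ at $0$. This is onto, because $H^1(\PP^1,F_w^*T_X(-2))=0$. Hence $\xi$ does not vanish on the derivative for $w$ in a nonempty open set $W'\subset W$.

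Spread $W'$ out to a smooth scheme over a nonempty open set $C^\circ\subset C$. We take $C^\circ$ disjoint from the support of $A$ and from the images of the teeth of $\Gamma_1$. We also take it so small that each point of this scheme, lying over $c\in C^\circ$, gives an embedded $\PP^1$ through $\sigma_0(c)$ on which $T_{\cX/C}$ is ample and whose tangent direction at $\sigma_0(c)$ is not killed by $\xi(c)$. Lemma~1 now provides a new tooth. Let $\Gamma^+$ be the enlarged comb.

We have $\mathrm{Hom}(E_{\Gamma^+},\omega_C(A))\subset\mathrm{Hom}(E_{\Gamma_1},\omega_C(A))$. The smaller space does not contain $\xi$, since $\xi$ sends a section with a pole in the direction of the new tooth to a section with a pole. By duality, this contradicts the choice of $\Gamma_1$. The claim follows.

Applying Lemma~2 to $\Gamma_1$, we obtain a variety $M_1$ of free sections, with $M_1(k)$ dense and with a smooth evaluation map $\ev_1:M_1\times C\to\cX$.

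\medskip
(5) From now on $W$ denotes the family (b) of Koll\'ar's theorem. Spread it out to a smooth scheme $\cW$ over a nonempty open set of $C$, with a smooth $C$-morphism
$$F:\cW\times\PP^1\to\cX$$
such that each $F_w$ is a closed immersion and each $F_w^*T_{\cX/C}$ is ample. The scheme $\cW_\kb$ is irreducible, because $W$ is geometrically irreducible.

The image of $F$ is a nonempty open set. Since $\ev_1$ is dominant, we may choose $\sigma\in M_1(k)$ whose image meets it. Then $F^{-1}(\sigma(C))$ is nonempty and smooth over $\sigma(C)\simeq C$. By Lemma~1 it has a closed point $\tau$ with the same residue field as its image $c\in C$, and this field is separable over $k$. Let $d=[k(c):k]$. The point $\tau$ gives a tooth through $\sigma(c)$. Let $\Gamma$ be the comb formed by $\sigma$ and this tooth.

The bundle $E_\Gamma$ contains $E_\sigma$, so it is positive. Let $H$, $M$ and $\ev$ be given by Lemma~2 for $\Gamma$. Let $e:M_K\to X$ be the generic fibre of $\ev$ over $C$. These are the objects of Theorem~1. Property (i) holds by (1), and it remains to prove (ii).

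\medskip
(6) In this step and the next two we work over $\kb$, and omit it from the notation. We show:

\smallskip
(6.1) \emph{For every nonempty open set $\cW'\subset\cW$, some point of $H$ corresponds to a comb which has a tooth $F_w(\PP^1)$ with $w\in\cW'$.}
\smallskip

Put
$$P=(M_1\times C)\times_\cX(\cW\times\PP^1).$$
The projection $P\to M_1$ is smooth because $F$ is smooth. The projection $P\to\cW$ is smooth because $\ev_1$ is smooth. In the $d$-fold fibre product of $P$ over $M_1$, let $Q$ be the open set where the $d$ images in $C$ are distinct. A point of $Q$ consists of a section and $d$ teeth which meet it in distinct fibres. Gluing the universal section and the universal teeth along the marked points gives a flat family of combs in $\cX$. We thus get a morphism from $Q$ to the Hilbert scheme.

Let $Q'\subset Q$ be the inverse image of $H$. It is open. It is nonempty, since it contains the point formed by $\sigma$ and the $d$ geometric points above $\tau$. The map $Q'\to P\to\cW$ given by the first tooth is smooth, so its image is open. As $\cW$ is irreducible, this image meets $\cW'$. This proves (6.1).

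\medskip
(7) Let $G$ be a finite group. The \emph{monodromy group} of a $G$-torsor over a connected noetherian scheme is the stabilizer of a connected component of the torsor. It is defined up to conjugacy, and its index in $G$ is the number of components. We need the following semicontinuity statement; compare \cite[\S1]{CT} and \cite[\S2]{Ko3}.

\begin{lemma}
Let $H$ be a smooth connected variety over an algebraically closed field. Let $Z\to H$ be a smooth morphism of finite type whose geometric generic fibre is connected. Let $V\to Z$ be a $G$-torsor, with monodromy group $G'$ over that fibre. Then the monodromy group of $V$ over any connected component of any closed fibre of $Z\to H$ is contained in a conjugate of $G'$.
\end{lemma}

\begin{proof}
Choose a finite extension of the function field of $H$ over which all components of the geometric generic fibre of $V\to H$ are defined. Let $H'$ be the normalization of $H$ in it. Put $Z'=Z\times_HH'$ and $V'=V\times_HH'$. These schemes are smooth over $H'$, hence normal. Their connected components are therefore irreducible and, by flatness, correspond to those of their generic fibres. So $Z'$ is connected, and $V'\to Z'$ has monodromy group $G'$. Since $H'\to H$ is onto, every closed fibre of $Z\to H$ is a fibre of $Z'\to H'$. Restriction to a connected subscheme can only decrease the monodromy group.
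\end{proof}

(8) We can now prove the Bertini theorem for the family $M$.

\smallskip
(8.1) \emph{Let $\cY\to\cU\subset\cX$ be a cover of the $\kb$-variety $\cX$. Then the geometric generic fibre of $\ev^*\cY\to M$ is connected.}
\smallskip

Passing to a Galois closure, we may replace $\cY$ by a connected $G$-torsor $\cV\to\cU$. We are free to shrink $\cU$, since a smooth curve is connected if it has a connected dense open subset.

Let $L$ be the algebraic closure of $\kb(C)$ in the function field of $\cV$. It is finite and separable over $\kb(C)$. The group $G$ acts on $L$, and the fixed field is $\kb(C)$ because $X$ is geometrically integral. Thus $\mathrm{Gal}(L/\kb(C))=G/G_0$ for a normal subgroup $G_0$ of $G$. Let $C_L$ be the normalization of $C$ in $L$. After shrinking $\cU$, we may assume that $C_L\to C$ is \'etale over $\pi(\cU)$ and that
$$\cV/G_0=\cU\times_CC_L.$$

The $\Kb$-scheme $\cV\times_C\mathrm{Spec}\,\Kb$ has $[G:G_0]$ connected components. Each is irreducible and dominates $X_\Kb$. By part (b) of Koll\'ar's theorem, $F_w^*\cV$ has exactly $[G:G_0]$ components for general $w\in W(\Kb)$. The number of geometric components of a fibre is a constructible function \cite[(9.7.9)]{EGA}. So the same holds for all $w$ in a nonempty open set $\cW'\subset\cW$. For a closed point $w\in\cW'$, the curve $F_w(\PP^1)$ lies in a fibre of $\pi$, over which $\cV/G_0$ is trivial. The monodromy group of $F_w^*\cV$ is therefore contained in $G_0$ and has the same index as $G_0$. It equals $G_0$.

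In the universal curve over $H$, let $Z$ be the open set of points at which the curve is smooth over $H$ and which map into $\cU$. The geometric generic fibre of $Z\to H$ is an open subset of the generic section. It is nonempty because $\ev$ is dominant. Let $G'$ be the monodromy group of $\cV$ over it.

By (6.1), some closed fibre of $Z\to H$ has a connected component which is a dense open subset of $F_w^{-1}(\cU)$, with $w\in\cW'$. Lemma~3 shows that a conjugate of $G'$ contains $G_0$. Since $G_0$ is normal, $G'\supset G_0$. On the other hand, the pull-back of $\cV/G_0$ to the geometric generic section is an open subset of a base change of the irreducible $\kb$-curve $C_L$. It is connected, so $G'$ maps onto $G/G_0$. Hence $G'=G$, which is (8.1).

\medskip
(9) We return to the field $k$. Let $Y\to U$ be a cover of $X$, and spread it out to a cover $\cY\to\cU$ of $\cX$. The connected components of $\cY_\kb$ are permuted transitively by $\mathrm{Aut}(\kb/k)$. By (8.1) and \cite[(9.7.7)]{EGA}, there is a dense open set $M_Y\subset M$ such that each component has connected pull-back along each section $\sigma_m$ with $m\in M_Y(\kb)$.

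Let $m\in M_Y(k)$. These pull-backs are again permuted transitively, so the smooth $k$-curve $\sigma_m^*\cY$ is connected. It is geometrically connected if $\cY$ is. It is finite \'etale over the nonempty open set $\sigma_m^{-1}(\cU)\subset C$, and its generic fibre is the fibre of $Y$ at $e(m)$. This proves (ii).

Finally, take finitely many covers $Y_i$ of degree at least $2$ and a nonempty open set $U\subset X$, viewed as a cover of degree one. The intersection of $M_U$ and the $M_{Y_i}$ contains a $k$-point $m$. The point $e(m)$ lies in $U(K)$ and lifts to no $Y_i(K)$. Thus $X(K)$ is not thin. \qed

\section{Corollaries}

The family $M$ exists over any ground field. Largeness is needed only to find rational points on it. To descend from $k((s))$ we argue as in \cite[\S2]{CT}.

\begin{theorem}
Let $k$ be any field, $C$ a smooth, projective, geometrically connected $k$-curve, and $K=k(C)$. Let $X$ be a smooth, projective, separably rationally connected $K$-variety with a $K$-point. There exist a smooth, geometrically integral $k$-variety $M$ with a $k((s))$-point, and a $K$-morphism $e:M_K\to X$, with the following property.

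Let $k'\supset k$ be a field, and let $Y$ be a cover of $X\times_Kk'(C)$ such that $Y\times_{k'}\overline{k'}$ is connected. Then there is a dense open set $M_Y\subset M_{k'}$ such that, for every field $k''\supset k'$ and every $m\in M_Y(k'')$, the fibre of $Y$ at $e(m)\in X(k''(C))$ is the spectrum of a regular field extension of $k''$.
\end{theorem}

\begin{proof}
As before we may assume $\dim X\ge3$. Choose $\cX$ and $A$ over $k$ as in (1) and (3). The free sections form a smooth open subscheme $\Sigma$ of the Hilbert scheme of $\cX/k$.

The field $k_1=k((s))$ is large. Section~1, applied to $\cX_{k_1}$, produces a connected open subscheme of $\Sigma_{k_1}$ which has a $k_1$-point and satisfies (8.1). It maps into a connected component $M$ of $\Sigma$. Since $M$ has a $k_1$-point and $k$ is algebraically closed in $k_1$, the variety $M$ is geometrically integral. Our open subscheme is therefore dense in $M_{k_1}$. Geometric connectedness is insensitive to field extension, so $M$ satisfies (8.1) for all covers of $\cX_\kb$.

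We claim that (8.1) then holds over every algebraically closed field $\Lambda\supset\kb$. A cover of $\cX_\Lambda$ is a geometric generic fibre of a family of covers of $\cX_\kb$, parametrized by an integral $\kb$-variety $B$. After shrinking $B$, all members of the family are connected. Consider the set of points $(m,b)$ of $M_\kb\times B$ for which the cover indexed by $b$ has geometrically connected pull-back along $\sigma_m$. This set is constructible \cite[(9.7.7)]{EGA}, and it is dense in $M_\kb\times\{b\}$ for each $b\in B(\kb)$. It therefore contains the generic point, and the claim follows.

Take $\Lambda=\overline{k'}$ and spread $Y$ out to a cover $\cY$ of $\cX_{k'}$. By constructibility again, $\ev^*\cY\to M_{k'}$ has geometrically connected fibres over a dense open set $M_Y$. These fibres are smooth curves, and one concludes as in (9).
\end{proof}

\noindent\emph{Remarks and corollaries}

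\medskip
(1) \emph{Let $k$ be a large field of characteristic zero and $K=k(C)$. Every $K$-unirational variety has the Hilbert property.} Indeed, the property is birational, and a smooth projective model is rationally connected and has a $K$-point. Theorem~1 also applies to every smooth Fano variety over $K$ with a $K$-point. In any characteristic it applies to every del Pezzo surface of degree one, since such a surface is geometrically rational and has a $K$-point. If $k$ is algebraically closed, the point $x_0$ of Theorem~1 always exists (\cite{GHS}, \cite{dJS}).

\medskip
(2) \emph{In Theorem 1, the set $X(K)$ is not a union of fewer than $\mathrm{card}(k)$ thin sets.} By (ii), it suffices to show that $M(k)$ is not covered by fewer than $\mathrm{card}(k)$ proper closed subsets $Z_i$ of $M$.

Choose $m_0\in M(k)$ and an \'etale map from a neighbourhood of $m_0$ to $\Aff^r$ which sends $m_0$ to $0$. The image of each $Z_i$ lies in a hypersurface. By induction on $r$, the set $k^r$ is not a union of fewer than $\mathrm{card}(k)$ hypersurfaces. So some $k$-line through $0$ lies in none of them. The component through $m_0$ of the inverse image of this line is a smooth curve which meets each $Z_i$ in a finite set. By a theorem of Pop (see \cite{Fe}), a smooth curve with a rational point over a large field $k$ has $\mathrm{card}(k)$ rational points. One of these lies outside all the $Z_i$.

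\medskip
(3) \emph{Let $X_0$ be a smooth, projective, separably rationally connected variety over a large field $k$, with a $k$-point. Then $X_0$ has the Hilbert property over every Hilbertian field $k'\supset k$.}

Let finitely many covers $Y_i$ of $X_0\times_kk'$ be given, of degree at least $2$. We may assume that they lie over the same open set $U$, as small as we please. We may also assume that they are geometrically connected, since otherwise they have no $k'$-point. Apply Theorem~2 to $C=\PP^1$ and $X=X_0\times_kk(t)$. As $k$ is large, $M(k)$ is dense in $M$, hence in $M_{k'}$. We obtain a morphism $\PP^1\to X_0$ along which each $Y_i$ pulls back to a cover of $\PP^1_{k'}$. Since $k'$ is Hilbertian, some $k'$-point of $\PP^1$ maps into $U$ and lifts to none of these covers.

In particular, the question of the introduction has a positive answer over every large Hilbertian field of characteristic zero. An example is the fraction field of $\mathbf C[[x,y]]$ (see \cite{Po2}). This case, $k'=k$, can also be read off from \cite[Thm.~3, Cor.~5]{Ko3}.

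\medskip
(4) Let $k=\mathbf F_q$, let $X$ be as in Theorem~2, and let $Y$ be a cover of $X$ with $Y\times_k\kb$ connected. By the Lang--Weil estimates, $M_Y$ has an $\mathbf F_{q^n}$-point for all large $n$. So for all large $n$ there is a point of $X(\mathbf F_{q^n}(C))$ whose fibre is the spectrum of a regular extension of $\mathbf F_{q^n}$. The bound on $n$ depends on $Y$, so this does not prove the Hilbert property over any global field.

\medskip
(5) Let $k$ be large of characteristic zero, $K=k(C)$, and $G\subset\mathrm{SL}_n$ a finite $K$-group scheme. By Hilbert's Theorem 90, every $G$-torsor over $K$ is a fibre of $\mathrm{SL}_n\to\mathrm{SL}_n/G$. Theorem~1 and Krasner's lemma give a $G$-torsor over $K$ which is the spectrum of a regular extension of $k$ and agrees with a given torsor at finitely many given places. This recovers the solvability of split embedding problems over $K$ (\cite{Po1}, \cite{HS}).

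The same example shows that Theorem~1 for $k=\mathbf Q$ would solve the inverse Galois problem. We do not know whether the conclusion of (1) holds over $\mathbf C(x,y)$.

\section*{Appendix}

Here $k$ is an uncountable field of characteristic zero such that $k^*/k^{*2}$ is countable, for instance $\mathbf C$, $\mathbf R$ or a $p$-adic field. As before, $K=k(C)$. We show that the conclusion of Remark (2) holds only for rationally connected varieties.

\begin{propone}
Let $Z$ be a smooth, projective, geometrically integral $K$-variety of positive dimension which is not geometrically uniruled. Then $Z(K)$ is a countable union of thin sets.
\end{propone}

\begin{proof}
Let $\cZ\to C$ be a flat projective model of $Z$. The set $Z(K)$ is the set of $k$-points of the scheme of sections of $\cZ\to C$, which is a countable union of quasi-projective $k$-schemes. Stratify this scheme into smooth connected subvarieties. Those which have a $k$-point are geometrically integral. Let $N$ be one of them, with evaluation map $e:N_K\to Z$. It suffices to show that $e(N(k))$ is a countable union of thin sets. This is clear unless $e$ is dominant, which we now assume.

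We first show that $\dim N=\dim Z$, by Mori's bend-and-break argument (see \cite[II.5]{Ko1}). Suppose $\dim N>\dim Z$, and work over $\kb$. Let $z$ be a closed point in the image of $N\times C\to\cZ$, lying over $c\in C$. The fibre over $z$ has positive dimension. So there are a smooth connected projective curve $B$ and a nonconstant family of sections through $z$, parametrized by an open set of $B$. This family defines a rational map $g:B\times C\dashrightarrow\cZ$ over $C$ which contracts $B\times\{c\}$ to $z$.

If $g$ were defined at all points of $B\times\{c\}$, the rigidity lemma would make the family constant. So $g$ is undefined at some point $(b,c)$. Resolve $g$ by blowing up points. The exceptional fibre over $(b,c)$ is a connected union of rational curves. It is not contracted, it maps into $\cZ_c$, and it meets the strict transform of $B\times\{c\}$. Hence $z$ lies on a rational curve in $\cZ_c$.

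Thus rational curves in the fibres cover a dense open subset of $\cZ$. They form countably many families and $\kb$ is uncountable, so one family dominates $\cZ$. Then $Z$ is geometrically uniruled, contrary to the assumption.

So $e$ is generically finite, and $\dim N>0$. Choose a dense open set $N'\subset N$ and a unit $\varphi$ on $N'$ which is not a square in $\kb(N)$. For $a$ in a set of representatives of $k^*/k^{*2}$, let $N_a\to N'$ be the double cover $y^2=a\varphi$. The variety $N_a$ is geometrically integral, and $N_{a,K}\to Z$ is generically finite of degree at least $2$. The image of $N_a(k)$ in $Z(K)$ is therefore thin. These countably many images cover $e(N'(k))$. The image of $(N\setminus N')(k)$ is not Zariski dense, for reasons of dimension.
\end{proof}

\begin{proptwo}
Assume moreover that $k$ is large. For a smooth, projective, geometrically integral $K$-variety $X$, the following are equivalent:
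\begin{itemize}
\item[(a)] $X$ is rationally connected and has a $K$-point;
\item[(b)] $X(K)$ is not a countable union of thin sets.
\end{itemize}
\end{proptwo}

\begin{proof}
By Remark (2) of Section 2, (a) implies (b). Assume (b). Clearly $X(K)\ne\emptyset$. Let $X\dashrightarrow Z$ be the maximal rationally connected fibration \cite[IV.5]{Ko1}, with $Z$ smooth and projective over $K$. Its generic fibre is geometrically integral, so each cover of $Z$ pulls back to a cover of $X$ of the same degree. The inverse image of a thin set is therefore thin.

If $X$ were not rationally connected, $Z$ would have positive dimension and would not be geometrically uniruled \cite[Cor.~1.4]{GHS}. By Proposition A.1, $Z(K)$ would be a countable union of thin sets. So would $X(K)$, contrary to (b).
\end{proof}

\end{document}
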